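\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\DeclareMathOperator{\Li}{Li_2}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbH}{\mathbb H}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Optimality of the Brjuno condition for quadratic vector fields on $\bbC^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Brjuno condition for linearization of a saddle is optimal in the class of quadratic vector fields.
First, for each irrational $\alpha>0$ and all small real $a\neq0$, the Lotka--Volterra system $\dot x=x(1-y+iax)$, $\dot y=\alpha y(x-1)$ is linearizable at the origin if and only if $\alpha$ is a Brjuno number.
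Second, for each non-Brjuno $\alpha$ and each $n\geq2$, the linearizable vector fields of degree at most $n$ with eigenvalues $1$ and $-\alpha$ form a pluripolar set.
\end{abstract}

\section{Introduction}

Let $\alpha>0$ be irrational, and take a polynomial vector field on $\bbC^2$ with a saddle at the origin,
\begin{equation}\label{eq:saddle}
\dot x=x+V_1(x,y),\qquad \dot y=-\alpha y+V_2(x,y),
\end{equation}
where $V_1$ and $V_2$ have no constant or linear terms.
We call it \emph{linearizable} if a germ of a biholomorphism at the origin takes its foliation to the foliation of its linear part.
This is orbital linearizability, so a non-linearizable field is not analytically conjugate to its linear part either.

We write $\mathcal A_n(\alpha)$ for the affine space of fields \eqref{eq:saddle} of degree at most $n$, and $\mathcal L(\alpha)\subset\mathcal A_2(\alpha)$ for the subspace of Lotka--Volterra systems
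\[
\dot x=x(1+a_{11}x+a_{12}y),\qquad \dot y=y(-\alpha+a_{21}x+a_{22}y).
\]

Let $q_j$ be the denominators of the convergents of $\alpha$.
If $\alpha$ is a \emph{Brjuno number}, that is, $\sum q_j^{-1}\log q_{j+1}<\infty$, then every analytic saddle with eigenvalues $1$, $-\alpha$ is linearizable \cite{Brj}.
For analytic germs, the converse follows from the work of J.-C.~Yoccoz and R.~P\'erez-Marco.

\begin{theorem*}[see \cite{Yoc,PMY}]
For each non-Brjuno $\alpha$ there exists a non-linearizable germ of an analytic vector field with eigenvalues $1$, $-\alpha$.
\end{theorem*}

These germs are obtained by realizing a prescribed holonomy map, and the construction does not produce polynomials.
For maps of one variable, the polynomial question is settled.
Yoccoz \cite{Yoc} proved that $z\mapsto e^{2\pi i\alpha}z+z^2$ is linearizable only for Brjuno $\alpha$.
This was recently extended to all nonlinear polynomials by Dudko, Luo and Zhang \cite{DLZ}, and to rational maps and meromorphic functions of finite type by Geyer \cite{Gey}.
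These proofs use the global covering structure of the map, which is not available for the holonomy of a polynomial foliation.

For polynomial vector fields there is a dichotomy, due to P\'erez-Marco \cite[Theorem 5]{PM} and based on an idea of Ilyashenko \cite{Il79}.
In a polynomial family with a fixed non-resonant linear part, the linearizing series converges either for all parameters or only on a set of zero capacity.
The dichotomy does not say which case occurs.
Quadratic and Lotka--Volterra saddles were studied in detail by Christopher, Marde\v si\'c and Rousseau \cite{CMR,CR}, who found many families that are linearizable regardless of the arithmetic of $\alpha$.
Non-linearizable examples can be obtained by approximation with resonant saddles, provided that $\alpha$ is extremely close to rational numbers.
For an arbitrary non-Brjuno $\alpha$, we have not found in the literature a non-linearizable polynomial saddle of any degree.

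In Section~\ref{sec:LV} we show that divergence is typical for every non-Brjuno $\alpha$, already in degree two.

\begin{theorem}\label{thm:generic}
Let $\alpha>0$ be an irrational non-Brjuno number.
In $\mathcal L(\alpha)$, and in $\mathcal A_n(\alpha)$ for each $n\geq2$, the linearizable fields are contained in a countable union of compact pluripolar sets.
\end{theorem}

In particular, almost every field in these spaces is non-linearizable, and so is almost every field with real coefficients.
Theorem~\ref{thm:generic} follows from an explicit example, which plays the role of the quadratic polynomial.

\begin{theorem}\label{thm:example}
For each irrational $\alpha>0$ there exists $a_0>0$ such that for real $a$ with $0<|a|<a_0$, the field
\begin{equation}\label{eq:LV}
\dot x=x(1-y+iax),\qquad \dot y=\alpha y(x-1)
\end{equation}
is linearizable if and only if $\alpha$ is a Brjuno number.
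For each $n\geq2$, the same holds for all fields in some neighborhood of \eqref{eq:LV} in $\mathcal A_n(\alpha)$.
\end{theorem}

For $a=0$ this is the classical predator--prey system.
It is integrable, and linearizable for every $\alpha$.
For small $a\neq0$, the holonomy of the saddle has a branch point of exponent $1+\eps$, with $\eps$ small and almost real.
The branch point is created by the second singular point, which lies near $(1,1)$.
In Section~\ref{sec:renorm} we show that maps with such a branch point form a class invariant under renormalization, for all irrational rotation numbers.
The exponent does not change, so the renormalizations never approach a rigid rotation.
Hence every term of the Brjuno series reduces the domain of linearization.

Renormalization by gluing is due to Douady, Ghys and Yoccoz \cite{Yoc}; for its near-parabolic version see \cite{Sh}.
An invariant class of maps with a critical point was constructed by Inou and Shishikura \cite{IS} for rotation numbers of high type, and Cheraghi \cite{Che} proved that the Brjuno condition is optimal in it.
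Our class is a complex relative of circle maps with a break \cite{KV}.
We also rescale a monodromy map to bring it close to its linear part, a standard device for polynomial foliations, see \cite{Il78} and \cite[Lemma 2]{GK}.

\section{Preliminaries}

Here we fix notation and give the versions of standard tools that we need.
The letters $C$ and $c$ denote positive absolute constants, which may change from line to line.
Outside Section~\ref{sec:LV}, the constants in $O(\cdot)$ are absolute as well.
We write $\bbH$ for the upper half-plane, $T(w)=w+1$, and $z=e^{2\pi iw}$.

\subsection{Brjuno numbers and linearizing maps}

For an irrational $\gamma$, put $\gamma_0=\dist(\gamma,\bbZ)$, $\gamma_{j+1}=\dist(1/\gamma_j,\bbZ)$, and
\[
\mathcal B(\gamma)=\sum_{j\geq0}\gamma_0\cdots\gamma_{j-1}\log\frac1{\gamma_j}.
\]
This sum is finite if and only if $\gamma$ is a Brjuno number, and the set of Brjuno numbers is invariant under $\mathrm{PGL}_2(\bbZ)$, see \cite{Yoc,MMY}.

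Let $F$ be holomorphic for large $\Im w$ and commute with $T$, and let $F(w)-w\to\gamma$ as $\Im w\to+\infty$.
In the coordinate $z$, this is a germ with multiplier $e^{2\pi i\gamma}$.
If it is linearizable, there is a unique $\psi$ commuting with $T$ such that $F(\psi(\zeta))=\psi(\zeta+\gamma)$ for large $\Im\zeta$, and $\psi(\zeta)-\zeta\to0$.

\begin{definition}
The \emph{height} $h(F)$ is the least $h\geq0$ such that $\psi$ extends univalently to $\{\Im\zeta>h\}$.
If $F$ is not linearizable, we put $h(F)=\infty$.
\end{definition}

We shall use Koebe's theorem in the following form.
Let $\psi$ be univalent on $\{\Im\zeta>h\}$ and commute with $T$, and let $\psi(\zeta)-\zeta\to c_\psi$.
Then $|\psi(\zeta)-\zeta-c_\psi|<1/100$ for $\Im\zeta>h+C$.
The inverse is defined for $\Im w>h+\Im c_\psi+C$ and satisfies the analogous estimate there.

\subsection{Fatou coordinates}

The next two lemmas are variants of known statements, cf.\ \cite{Yoc,Sh}.
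For $P\geq2$, $R_0\geq10$ and $0<\eta\leq1$, put
\begin{align*}
Q=Q(P,R_0,\eta)&=\{0<\Re t<P,\ \Im t>-R_0-\eta\dist(\Re t,\{0,P\})\},\\
Q'&=\{\tfrac18<\Re t<P-\tfrac98,\ t-2i\in Q\},\\
Q''&=\{\tfrac14<\Re t<P-\tfrac14,\ t-5i\in Q\}.
\end{align*}

\begin{lemma}\label{lem:fatou}
Let $f$ be holomorphic in $Q'$, with $|f(t)-t-1|\leq k\leq c\eta$.
Then there is a univalent $\Phi\colon Q''\to\bbC$ such that $\Phi(f(t))=\Phi(t)+1$ whenever $t,f(t)\in Q''$.
Conversely, $\Phi(t')=\Phi(t)+j$ with $j\in\mathbb N$ implies $t'=f^j(t)$.
If $kP\leq1$, then $|\Phi'-1|\leq CkP$ at the points at distance at least $1/40$ from $\partial Q''$.
\end{lemma}

\begin{proof}
Multiplying $f-T$ by a cutoff function, we get a diffeomorphism $\tilde f$ of $\bbC$ which is $O(k)$-close to $T$ in $C^1$ and equals $f$ on
\[
Q_1=\{\tfrac3{16}<\Re t<P-\tfrac{19}{16},\ t-3i\in Q\}.
\]
For $\Re t=(P-1)/2$ and $0\leq s\leq1$, put $\Xi(t+s)=(1-s)t+s\tilde f(t)$.
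On this central strip, $\Xi$ is $O(k)$-close to the identity in $C^1$.
The rule $\Xi\circ T=\tilde f\circ\Xi$ extends it to a homeomorphism of $\bbC$.

Extend the Beltrami coefficient of $\Xi$ from the central strip periodically.
Let $\Psi$ be the quasiconformal homeomorphism of $\bbC$ with this coefficient that fixes $0$ and $1$.
It commutes with $T$.
So $\Phi=\Psi\circ\Xi^{-1}$ conjugates $\tilde f$ to $T$, and it is conformal in the $\Xi$-image of the central strip.
The orbits of $\tilde f$ have slope $O(k)$, which is less than $\eta$.
Hence the orbit segment joining a point of $Q''$ to this image applies $\tilde f$ only at points of $Q_1$.
Thus $\Phi$ is holomorphic in $Q''$ off a locally finite family of smooth curves, and so everywhere in $Q''$.
The assertions about orbits follow as well.

A quasiconformal map with coefficient $O(k)$ that fixes $0$, $1$, $\infty$ is $O(k)$-close to the identity on a fixed disc \cite{Ahl}.
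This applies to $\Psi(t_0+\cdot)-\Psi(t_0)$ for every $t_0$.
Also, $\Xi^{-1}(t)=t+O(kP)$ in $Q''$.
The last assertion now follows from the Cauchy estimate.
\end{proof}

\begin{lemma}\label{lem:local}
Let $\Phi$ be univalent in $\{|\Re t|<0.7,\ |\Im t|<R\}$, $R\geq4$.
Suppose that $\Phi\circ f=\Phi+1$ and $|f(t)-t-1|\leq k\leq1/20$ in $\{|\Re t+\frac12|<0.1,\ |\Im t|<R-1\}$.
Then $\Phi'=1+O(k+e^{-R})$ on $[-\frac12,\frac12]$.
\end{lemma}

\begin{proof}
By the functional equation and Koebe's theorem, $|\Phi'|\leq C$ for $|\Re t|\leq0.65$, $|\Im t|\leq R-\frac32$.
Hence $\Phi(t+1)-\Phi(t)-1$ and its derivative are $O(k)$ for $|\Re t+\frac12|\leq0.05$, $|\Im t|\leq R-3$.

Given $t\in[-\frac12,\frac12]$, choose $x\in[-0.55,-0.45]$ with $x+0.05\leq t\leq x+0.95$.
Integrate $\pi^2\Phi'(s)\sin^{-2}\pi(s-t)$ over the boundary of the rectangle $x\leq\Re s\leq x+1$, $|\Im s|\leq R-3$.
The result is $2\pi i\Phi''(t)$.
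The vertical sides together give $O(k)$, and the horizontal ones give $O(e^{-R})$.
It remains to use $\Phi(\frac12)-\Phi(-\frac12)=1+O(k)$.
\end{proof}

\subsection{Slit domains and the dilogarithm}

Let $I_d=[-id,0]$, let $N_{d,r}$ be the $r$-neighborhood of $I_d$, where $r\leq1/8$, and put
\[
\Omega_d=\{\Im w>-d\}\setminus(I_d+\bbZ).
\]
We allow $d=\infty$, and call the integers the \emph{tips}.
Near $I_d$, the points of $\Omega_d$ have $\arg w\in(-\pi/2,3\pi/2)$.
Enlarge $\Omega_d$ by allowing all $\arg w\in[-3\pi/2,5\pi/2]$ for $w\in N_{d,r/2}\setminus\{0\}$, $\Im w>-d$, and do the same at the other slits.
This attaches a \emph{flap} to each side of each slit.
The resulting surface is denoted by $\widehat\Omega_{d,r}$.

Let $\Li(z)=\sum z^j/j^2$, continued to $\bbC\setminus[1,\infty)$.
The function
\[
L(w)=\frac i{2\pi}\Li(e^{2\pi iw})
\]
is holomorphic and $1$-periodic in $\Omega_\infty$.
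We have $L'(w)=\log(1-z)$ and $L(0)=i\pi/12$.
Hence $L$ extends to the flaps by $L(we^{\pm2\pi i})=L(w)\pm2\pi iw$.
Moreover, $|L(w)|\leq C\min(|z|,1+|\Im w|^2)$, and $|L(w)-L(0)|\leq C|w|^{1/2}$ for $|w|\leq1/2$.

Our maps will be close to $w+\gamma+\eps L(w)$.
For small $\gamma$ we compare them to a flow.
The next lemma says that for real $\eps$ the closed orbits of this flow reach the tip, with uniform estimates.
It is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:flow}
Let $\eps\neq0$ be real, let $\gamma>0$, and suppose that $\gamma+|\eps|\leq c$.
Put $P=1/\gamma$.
The equation $\chi'=\gamma+\eps L(\chi)$ has a solution with the following properties.
\begin{itemize}
\item[(a)] $\chi\colon\bbH\to\Omega_\infty$ is univalent, and $\chi(t+P)=\chi(t)+1$.
As $\Im t\to+\infty$, we have $\chi(t)-\gamma t\to c_\chi$, where $\Im c_\chi\geq\frac1{2\pi}\log^+\frac{|\eps|}\gamma-C$.
\item[(b)] $\chi$ extends across $(0,P)$ to $Q=Q(P,\eta/(\gamma+|\eps|),\eta)$ with values in $\widehat\Omega_{\infty,1/8}$, where $\eta>0$ is absolute.
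On $\bbH\cup Q$ we have $\Im\chi\geq-C$ and $|\eps e^{2\pi i\chi}|\leq C|\chi'|$.
\item[(c)] Put $\chi(t)=\chi(t+P)-1$ on $Q-P$.
For $(\gamma+|\eps|)|t|\leq c$ and $\arg t\in(-\pi/2,3\pi/2)$, the map $\chi$ is injective as a map to the Riemann surface of the logarithm, and
\[
\chi(t)=\left(\gamma+\tfrac{i\pi\eps}{12}\right)t\,\bigl(1+O(((\gamma+|\eps|)|t|)^{1/2})\bigr).
\]
Here the argument of the first factor is taken in $(-\pi/2,\pi/2)$.
\end{itemize}
\end{lemma}

\section{Renormalization of slit maps}\label{sec:renorm}

\subsection{Statement of the theorem}

Put $\langle w\rangle=\min(1,|w|^{1/2})$.

\begin{definition}
Let $\eps\in\bbC\setminus\{0\}$, $d\geq2$, $M\geq1$, $K>0$ and $0<r\leq1/8$.
A map $F(w)=w+\gamma+g(w)$, $\gamma\in\mathbb R$, is a \emph{slit map} with rotation number $\gamma$ and data $(\eps;d,M,K,r)$ if the following holds.
\begin{itemize}
\item[(S1)] $g$ is holomorphic and $1$-periodic in $\Omega_d$, and $g\to0$ as $\Im w\to+\infty$.
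\item[(S2)] There is $v\in\bbC$ such that $|F(w)-v-w|\leq M|\eps|\langle w\rangle$ in $\Omega_d$.
\item[(S3)] $F$ has continuous boundary values $F_+$ from the left and $F_-$ from the right on the interior of $I_d$.
They satisfy $F_\pm-v=m_\pm(F_\mp-v)$, where $m_\pm$ are holomorphic in $N_{d,r}$ and
\[
|m_\pm(u)-e^{\pm2\pi i\eps}u|\leq K|\eps||u|^2.
\]
\end{itemize}
\end{definition}

We always assume that $\eps$ is so small that $M|\eps|<r/10$ and $|m_\pm(u)-u|<r/10$.
By Morera's theorem, $F$ extends to $\widehat\Omega_{d,r}$ by
\begin{equation}\label{eq:monodromy}
F(we^{\pm2\pi i})-v=m_\pm(F(w)-v).
\end{equation}
By analytic continuation, \eqref{eq:monodromy} holds in $N_{d,r/2}$ whenever both arguments of $F$ lie in $\widehat\Omega_{d,r}$.

Adding an integer to $F$ changes neither the data nor the height.
The reflected map $-\overline{F(-\bar w)}$ is a slit map of the same height, with $\gamma$ and $\eps$ replaced by $-\gamma$ and $\bar\eps$.

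Let $D$ be a large absolute constant; the proof imposes finitely many lower bounds on it.
For $S\geq1$, denote by $\mathcal C(\eps,S)$ the class of slit maps with
\[
d=D,\qquad M=S^2D^4,\qquad K=S/D,\qquad r=1/(8S).
\]

\begin{theorem}\label{thm:slit}
For each $S\geq1$ and each irrational $\gamma$ there exists $\eps_0>0$ with the following property.
If $0<|\eps|<\eps_0$, $|\Im\eps|\leq|\eps|/D$, and $F\in\mathcal C(\eps,S)$ has rotation number $\gamma$, then
\[
2\pi h(F)\geq\mathcal B(\gamma)-2\log\frac1{|\eps|}-C.
\]
In particular, $F$ is linearizable only if $\gamma$ is a Brjuno number.
\end{theorem}

The main work is one step of renormalization.

\begin{lemma}\label{lem:key}
Let $S\geq1$, and let $\eps$ be small enough in terms of $S$, with $|\Im\eps|\leq|\eps|/D$.
Let $F\in\mathcal C(\eps,S)$ have an irrational rotation number $\gamma$, $|\gamma|<1/2$.
Suppose that $S=1$ or $|\gamma|\geq|\eps|^{1/3}$.
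Then there exists $G\in\mathcal C(\eps,S')$, where $S'=\max(1,2S/3)$, with rotation number $-1/\gamma$ and
\begin{equation}\label{eq:height}
|\gamma|\,h(G)\leq h(F)-\frac1{2\pi}\log^+\frac{|\eps|}{|\gamma|}+C.
\end{equation}
\end{lemma}

We first derive the theorem from it.

\begin{proof}[Proof of Theorem~\ref{thm:slit} modulo Lemma~\ref{lem:key}]
Choose $j_0$ with $(2/3)^{j_0}S\leq1$.
Choose $\eps_0$ so small that the lemma applies to the finitely many values of $S$ that occur, and $\gamma_j\geq\eps_0^{1/3}$ for $j<j_0$.
Apply the lemma repeatedly, each time reducing the rotation number modulo $1$.
After $j_0$ steps we are in $\mathcal C(\eps,1)$, where the rotation number is unrestricted.
We obtain maps $F_0=F,F_1,\dots$ with rotation numbers $\pm\gamma_j$ and
\[
2\pi h(F_j)\geq2\pi\gamma_jh(F_{j+1})+\log\frac1{\gamma_j}-\log\frac1{|\eps|}-C.
\]
Multiply by $\gamma_0\cdots\gamma_{j-1}\leq2^{-j}$ and sum over $j$.
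\end{proof}

\subsection{Comparison with the dilogarithm}

A slit map is nearly determined by its jump across the slit.
For this reason, errors do not accumulate under renormalization.

\begin{lemma}\label{lem:cauchy}
Let $F$ be a slit map with data $(\eps;d,M,K,r)$, and let $1\leq d_1\leq d-1$.
Put $E=g-\eps L$ and
\[
\Theta=\frac{K+M|\eps|}r+(M+d^2)e^{-2\pi(d-d_1)}.
\]
Then $|E(w)|\leq C\Theta|\eps|\min(|z|,d_1^3)$ in $\widehat\Omega_{d_1,r}$.
Moreover, $|E(w)-E(0)|\leq C\Theta|\eps||w|^{1/2}$ for $w\in\Omega_d$, $|w|\leq1/2$.
\end{lemma}

\begin{proof}
Put $\Theta_0=K+M|\eps|$ and $u=F(w)-v$.
Across $I_d$, the function $E$ continues as $E+J_\pm$, where $J_\pm=m_\pm(u)-u\mp2\pi i\eps w$.
By (S2) and (S3),
\begin{equation}\label{eq:jump}
|J_\pm(w)|\leq C\Theta_0|\eps|(|w|^{1/2}+|w|^2).
\end{equation}

In the strip $|\Re w|\leq1/2$, put $\vartheta(x-iy)=\max\bigl(0,1-\frac{4x}{r\min(y,1)}\bigr)$ for $x,y>0$, and $\vartheta=0$ elsewhere.
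Then $\widetilde E=E+\vartheta J_+$ extends continuously across the slit to a periodic function.
It is locally Lipschitz off the tips, and its $\bar\partial$-derivative vanishes in $\bbH$.
In the strip,
\[
|\bar\partial\widetilde E|=|J_+\bar\partial\vartheta|\leq Cr^{-1}\Theta_0|\eps|(|w|^{-1/2}+|w|^2).
\]

Apply the Cauchy--Pompeiu formula on the half-cylinder $\{\Im s>\frac12-d\}/\bbZ$, with the kernel $2\pi i/(e^{2\pi i(s-w)}-1)$.
The upper end contributes nothing, by (S1).
Away from its pole, the kernel is $O(\min(1,e^{2\pi\Im(s-w)}))$.
So the area integral is at most $Cr^{-1}\Theta_0|\eps|\min(|z|,1+|\Im w|^3)$.
The integral over the bottom circle is at most
\[
C|\eps|(M+d^2+\Theta_0d^2)e^{-2\pi(d+\Im w)}.
\]
This gives the first estimate in $\Omega_{d_1}$, and \eqref{eq:jump} extends it to the flaps.
The second estimate follows from the same formula, because
\[
\iint_{\bbC}|s|^{-1/2}\left|\frac1{s-w}-\frac1s\right|dA(s)=C|w|^{1/2}.\qedhere
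\]
\end{proof}

\subsection{One step of renormalization}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
By reflection we may assume that $\gamma>0$.
We speak of the \emph{regular case} if $\gamma\geq|\eps|^{1/3}$, and of the \emph{near-parabolic case} otherwise.
In the latter case $S=1$.
Put
\[
P=1/\gamma,\qquad d=\min\left(\tfrac34PD,\ \log\tfrac1{|\eps|}\right),\qquad R=\lceil d\rceil+2.
\]
Then $d\geq3D/2$, and $d=\log(1/|\eps|)$ in the near-parabolic case.
The letters $M,K,r,v,m_\pm$ refer to $F$.
We write $o(1)$ for quantities that tend to zero as $\eps\to0$ with $D$ and $S$ fixed, uniformly in $F$ and $\gamma$.
By \eqref{eq:monodromy}, the estimate (S2) holds on the flaps with $2M$ in place of $M$.

\paragraph{A chart in which $F$ is close to a translation.}
We construct a domain $Q=Q(P,R_0,\eta)$, a map $\chi$ on $\bbH\cup Q$, and a map $f$ on $\{\Im t>1\}\cup Q'$ such that
\begin{equation}\label{eq:chart}
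F\circ\chi=\chi\circ f,\qquad|f(t)-t-1|\leq k\leq C/D.
\end{equation}

In the regular case take $\chi(t)=\gamma t$, $c_\chi=0$, $R_0=P(D-1)$ and $\eta=1$.
Since $|g|\leq2M|\eps|$, we can take $k=2M|\eps|P$.
Note that $kP\leq2M|\eps|^{1/3}$.

In the near-parabolic case take $\chi$ and $Q$ from Lemma~\ref{lem:flow}, applied to $\eps_1=\Re\eps$.
Lemma~\ref{lem:cauchy}, applied to $F$ with $d_1=D/2$, has $\Theta\leq C/D$.
Together with Lemma~\ref{lem:flow}(b) and $|\Im\eps|\leq|\eps|/D$, it gives
\[
|F(\chi)-\chi-\chi'|\leq\frac CD|\eps e^{2\pi i\chi}|\leq\frac CD|\chi'|.
\]
Let $t\in Q'$ or $\Im t>1$, and let $t'$ lie in the convex hull of $t$ and the disc of radius $1/16$ about $t+1$.
Then $\chi'(t')/\chi'(t)=1+o(1)$.
Indeed, $\chi'=o(1)$, so $\chi$ moves by $o(1)$ between $t$ and $t'$.
If $\dist(\chi(t),\bbZ)\geq1/10$, we use $\chi''/\chi'=\eps_1L'(\chi)=O(\eps)$.
Otherwise $|\chi'(t)|\geq c|\eps|$, while $\chi'(t')-\chi'(t)=o(1)\eps$ by the continuity of $L$ up to the tip.
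Rouch\'e's theorem now gives a unique $f(t)$ in that disc satisfying \eqref{eq:chart}.

\paragraph{The Fatou coordinate.}
For large $D$, Lemma~\ref{lem:fatou} provides $\Phi$ on $Q''$.
The function $f(t)-t-1$ is $P$-periodic in $\{\Im t>1\}$ and tends to zero at $+i\infty$.
By the Schwarz lemma, its modulus is at most $ke^{-2\pi(\Im t-1)/P}$.
Apply Lemma~\ref{lem:local} to the rectangle centered at $t$ with half-height $\max(4,\frac12\Im t)$.
We get
\begin{equation}\label{eq:top}
|\Phi'(t)-1|\leq Ce^{-\Im t/P}\qquad\text{for }1\leq\Re t\leq P-1,\ \Im t\geq0.
\end{equation}
By the same lemma and the functional equation, $\Phi'\to1$ at $+i\infty$ uniformly in $0.3\leq\Re t\leq P-0.3$.

\paragraph{Rescaling at the tip.}
In the regular case $v=\gamma(1+O(M|\eps|P))$.
In the near-parabolic case, Lemma~\ref{lem:cauchy} gives $v=(\gamma+i\pi\eps_1/12)(1+O(1/D))$, hence $|\eps|/5\leq|v|\leq2|\eps|^{1/3}$.
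Put $F_*(u)=F(vu)/v$ and
\[
U_\pm=\{|\Re u\mp1|<0.7,\ |\Im u|<R\}.
\]
We take $\arg u\in(-\pi/2,3\pi/2)$ in $U_\pm$, and this selects the branch of $F$.
Define
\[
\tau(u)=\chi^{-1}(vu),\qquad\varphi_+=\Phi\circ\tau,\qquad\varphi_-=\Phi\circ(\tau+P).
\]
We claim that $\varphi_\pm$ extend to $U_\pm$, conjugate $F_*$ to $T$ there, and satisfy
\begin{equation}\label{eq:ends}
|\varphi_\pm'-1|\leq\kappa\ \text{ in }U_\pm,\qquad|F_*(u)-1-u|\leq\kappa|u|^{1/2}.
\end{equation}
Here $\kappa=CM|\eps|P^2$ in the regular case, and $\kappa=|\eps|^{1/3}$ in the near-parabolic case.
In both cases $\kappa d^2=o(1)$.

The second inequality follows from (S2), which gives the bound $2M|\eps||v|^{-1/2}|u|^{1/2}$.
In the regular case $\tau(u)=vu/\gamma$, and the first inequality follows from Lemma~\ref{lem:fatou}.

In the near-parabolic case we use Lemma~\ref{lem:flow}(c).
It shows that $\tau(u)=u(1+O(1/D))$ is defined and univalent for $0<|u|<10R$, $|\arg u-\frac\pi2|<\pi-\frac1{100}$, and conjugates $F_*$ to $f$.
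Both $P$ and $R_0$ are at least $c|\eps|^{-1/3}$, which is much larger than $R$.
So the formula for $\varphi_+$ makes sense for $0.3<\Re u<4R$, $|\Im u|\leq5$, and also for $2R<\Re u<4R$, $|\Im u|<3R$.
In the latter region, Lemma~\ref{lem:local} with half-height $R$ gives
\[
\varphi_+'=1+O(M|\eps|^{1/2}R^{1/2})\qquad\text{for }|\Re u-3R|\leq1,\ |\Im u|\leq R+1.
\]
Extend $\varphi_+$ to $U_+$ as $\varphi_+\circ F_*^{\,j}-j$, where $j=3R-1$.
For $|\Im u|\leq5$ this agrees with the original formula.
The derivative of $F_*^{\,j}$ in $U_+$ is $1+O(M|\eps|^{1/2}R^{3/2})$, and \eqref{eq:ends} follows for $\varphi_+$.
For $\varphi_-$ we use backward iterates in the same way.

\paragraph{The renormalized map.}
The map $F_*$ has a zero $u_*=-1+O(\kappa)$.
Add a constant to $\Phi$ so that $\varphi_-(u_*)=0$.
Put
\[
B=F_*\circ\varphi_-^{-1},\qquad A(s)=\varphi_+(1+s)-\varphi_+(1),\qquad v'=\varphi_+(1)-2.
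\]
The map $B$ is holomorphic in the whole rectangle $\Pi=\{|\Re w|<0.6,\ |\Im w|<d+1\}$, and $B(w)=w(1+O(\kappa d))$.
Also, $A(0)=0$ and $|A'-1|\leq\kappa$.
For $w\in\Pi$ with $\arg w\in[-\pi/2,3\pi/2]$, set
\begin{equation}\label{eq:G}
G(w)=\varphi_+\circ F_*^2\circ\varphi_-^{-1}(w)-2=v'+A\bigl(F_*(B(w))-1\bigr).
\end{equation}
Here $\arg B(w)=\arg w+o(1)$, and we must check that $vB(w)\in\widehat\Omega_{D,r}$.
In the regular case this holds because $vB(w)=\gamma w+o(1)$ and $\gamma(d+1)<D-1$.
In the near-parabolic case it holds because $vB(w)=o(1)$ and $|\arg v|\leq\pi/2+O(1/D)$.

The functional equations for $\varphi_\pm$ give $G(w+1)=G(w)+1$ when $w,w+1\in\Pi$.
By \eqref{eq:ends},
\begin{equation}\label{eq:weak}
|G(w)-v'-w|\leq C\kappa d^2\langle w\rangle.
\end{equation}

Now we extend $G$ upwards.
For $\Im w=3$ and $|\Re w|\leq1/2$, the point $t=\Phi^{-1}(w)$ equals $P-1+w+O(1/D)$, and \eqref{eq:G} reads
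\begin{equation}\label{eq:Gtop}
G(\Phi(t))=\Phi(f^2(t)-P)-2.
\end{equation}
These points $t$ form an arc from some $t_1$ to $f(t_1)$.
Consider the half-strip bounded by this arc, the vertical ray above $t_1$, and the $f$-image of the ray.
After its sides are glued by $f$, it is mapped by $\Phi$ isomorphically onto $\{\Im w\geq3\}/\bbZ$.
Formula \eqref{eq:Gtop} makes sense in the half-strip and respects the gluing.
So $G$ extends to $\Omega_d$ and commutes with $T$.
Since $\Phi'\to1$, we have $G(w)-w\to-P$ at $+i\infty$.
By the maximum principle, \eqref{eq:weak} holds in all of $\Omega_d$.

\paragraph{The jump of the renormalized map.}
By \eqref{eq:monodromy} and \eqref{eq:G}, the boundary values of $G$ satisfy the relations in (S3) with
\[
\tilde m_\pm(u)=A\bigl(v^{-1}m_\pm(vs)\bigr),\qquad s=A^{-1}(u).
\]
Put $r'=1/(8S')\leq3r/2$ and $K'=S'/D\geq2K/3$.
If $u\in N_{d,r'}$, then $vs\in N_{D,r}$.
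Indeed, $vs=\gamma u+o(1)$ in the regular case, and $vs=o(1)$ in the near-parabolic case.

Write $\mu=e^{\pm2\pi i\eps}$.
Then $v^{-1}m_\pm(vs)$ differs from $\mu s$ by at most $K|\eps||v||s|^2$.
The function $A(s)/s$ is $\kappa$-close to $1$, so its derivative is $O(\kappa)$.
Hence $|A(\mu s)-\mu A(s)|\leq C\kappa|\eps||s|^2$.
Since $|v|\leq\frac12+o(1)$, we obtain
\[
|\tilde m_\pm(u)-\mu u|\leq(K/2+o(1))|\eps||u|^2\leq K'|\eps||u|^2.
\]
Thus $G$ is a slit map with rotation number $-P$ and data $(\eps;d,M',K',r')$, where $M'=C\kappa d^2/|\eps|$.

\paragraph{Return to the class.}
Apply Lemma~\ref{lem:cauchy} to $G$ with $d_1=D$.
The first term of $\Theta$ is $8S'^2/D+o(1)$.
If $d=\log(1/|\eps|)$, the second term is $o(1)$, because $M'\leq1/|\eps|$.
Otherwise we are in the regular case, and $d-D\geq PD/4$.
Then the second term is at most $CS^2D^6P^4e^{-\pi PD/2}$.
For large $D$, this is less than $S'^2/D$ for all $P\geq2$.
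So $\Theta\leq10S'^2/D$, and in $\Omega_D$ we have
\[
|G(w)-v'-w|\leq C(D^2+\Theta D^3)|\eps|\langle w\rangle\leq S'^2D^4|\eps|\langle w\rangle.
\]
Therefore the restriction of $G$ to $\Omega_D$ belongs to $\mathcal C(\eps,S')$.

\paragraph{The height.}
We may assume that $h=h(F)<\infty$.
Let $\psi$ be the linearizing map of $F$, and put $\ell=\frac1{2\pi}\log^+(|\eps|/\gamma)$.
We claim that
\begin{equation}\label{eq:ell}
h\geq\ell-C,\qquad\Im c_\chi\geq\ell-C.
\end{equation}
In the regular case $\ell=0$, and there is nothing to prove.
In the near-parabolic case the second inequality is Lemma~\ref{lem:flow}(a).
For the first, Lemma~\ref{lem:cauchy} shows that $F$ has the form $e^{2\pi i\gamma}z(1+a_1z+\dots)$ in the coordinate $z$, with $a_1=-\eps(1+O(1/D))$.
So the second Taylor coefficient of $\psi$ in this coordinate is $a_1/(e^{2\pi i\gamma}-1)$.
By Bieberbach's inequality its modulus is at most $2e^{2\pi h}$, which proves \eqref{eq:ell}.

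Put $h_1=\max(h-\Im c_\chi,0)+C$ and
\[
\tilde\psi(\zeta)=\chi^{-1}\bigl(\psi(\gamma\zeta+c_\chi)\bigr).
\]
By Koebe's theorem, $\tilde\psi$ is defined and univalent for $\Im\zeta>Ph_1$, and $|\tilde\psi(\zeta)-\zeta|<P/50$.
It commutes with the translation by $P$, satisfies $f\circ\tilde\psi=\tilde\psi\circ T$, and $\tilde\psi(\zeta)-\zeta\to0$ at $+i\infty$.

The composition $\psi_G=\Phi\circ\tilde\psi$ is defined in the half-strip $|\Re\zeta-P/2|<0.3P$, $\Im\zeta>Ph_1$, whose width exceeds $1$.
It commutes with $T$, so it extends to the half-plane $\{\Im\zeta>Ph_1\}$.
The extension is univalent by the converse assertion of Lemma~\ref{lem:fatou}.
By \eqref{eq:Gtop}, $G(\psi_G(\zeta))=\psi_G(\zeta-P)$ for large $\Im\zeta$.

Finally, $\Phi$ vanishes at $P+\tau(u_*)=P-1+O(1/D)$.
Integrating \eqref{eq:top} along $\Re t=P-1$, we see that $\psi_G(\zeta)-\zeta$ tends to a constant of modulus at most $CP$.
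Hence $h(G)\leq P(h_1+C)$.
By \eqref{eq:ell}, $h_1\leq h-\ell+C$, and \eqref{eq:height} follows.
\end{proof}

\section{Non-linearizable Lotka--Volterra saddles}\label{sec:LV}

This section contains the proofs of Theorems~\ref{thm:generic} and~\ref{thm:example}.
From here to the end of the section, the constants in $O(\cdot)$ may depend on $\alpha$.

Put $\gamma=\alpha/(1+\alpha)$; it is a Brjuno number if and only if $\alpha$ is.
Blow up the origin, and use the coordinate $\xi=x/y$ on the exceptional divisor.
For every field $V$ of the form \eqref{eq:saddle}, the divisor is invariant, and its singular points are $\xi=0,\infty$.
Let $F_V$ be the holonomy along a clockwise loop around $\xi=0$, computed on the line $\Sigma=\{\gamma x+(1-\gamma)y=0\}$.
Its multiplier is $e^{2\pi i\gamma}$.
A linearization of $V$ lifts to the blow-up, so if $V$ is linearizable, then $F_V$ is linearizable too.

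Let $V_0$ be the field \eqref{eq:LV} with $a=0$.
It has a singular point $O_1=(1,1)$ with eigenvalues $\pm i\sqrt\alpha$.
Let $\nu$ be the supremum of $|V-V_0|$ on a fixed ball, large enough in terms of $\alpha$.
For small $\nu$, the field $V$ has a singular point near $O_1$.
Write the ratio of its eigenvalues as $\lambda_1/\lambda_2=-(1+\eps)$; their order is fixed in the proof below.

\begin{lemma}\label{lem:holonomy}
There is $C_1=C_1(\alpha)$ such that for $\nu<1/C_1$ the following holds.
In a suitable linear coordinate $z=e^{2\pi iw}$ on $\Sigma$, the map $F_V$ satisfies \textup{(S1)--(S3)} with rotation number $\gamma$, $d=D$ and $r=1/C_1$, and with both $M|\eps|$ and $K|\eps|$ replaced by $C_1\nu$.
\end{lemma}

We prove this lemma at the end of the section, after deducing the theorems.

\begin{proof}[Proof of Theorem~\ref{thm:example}]
For Brjuno $\alpha$, apply Brjuno's theorem \cite{Brj}.
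Suppose that $\alpha$ is not a Brjuno number.
The field \eqref{eq:LV} has a singular point at $(1,1+ia)$, with $\lambda_1+\lambda_2=ia$ and $\lambda_1\lambda_2=\alpha(1+ia)$.
Thus
\[
\eps=-\frac{\lambda_1+\lambda_2}{\lambda_2}=\pm\frac a{\sqrt\alpha}+O(a^2).
\]
For small real $a\neq0$ we get $|\Im\eps|<|\eps|/D$ and $\nu<C_2|\eps|$, where $C_2=C_2(\alpha)$.
These inequalities persist under small perturbations in $\mathcal A_n(\alpha)$.
By Lemma~\ref{lem:holonomy}, $F_V\in\mathcal C(\eps,S)$ with $S$ depending only on $\alpha$.
For small $a$, Theorem~\ref{thm:slit} shows that $F_V$ is not linearizable.
Hence $V$ is not linearizable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
We apply the argument of Ilyashenko and P\'erez-Marco \cite{Il79,PM} to the holonomy.
In the chart $(\xi,y)$ the foliation is given by $dy/d\xi=\sum_{j\geq0}b_j(\xi)y^{j+1}$, where $b_j$ is a polynomial of degree at most $j$ in the coefficients of $V$.
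By induction, the same degree bound holds for the coefficient of $y^{j+1}$ in $F_V$, and then for the coefficient $\psi_j(V)$ of $y^{j+1}$ in its formal linearizing series.

The fields with linearizable $F_V$ form the union of the compact sets
\[
\mathcal E_N=\{V:\ \|V\|\leq N,\ |\psi_j(V)|\leq N^j\text{ for all }j\geq1\}.
\]
Suppose that some $\mathcal E_N$ is not pluripolar in the space under consideration.
By the Bernstein--Walsh inequality \cite[Chapter 5]{Kl}, for each $V$ there is $C_V$ such that $|p(V)|\leq C_V^{\deg p}\max_{\mathcal E_N}|p|$ for all polynomials $p$.
Then the linearizing series converges for every $V$.
But the space contains the field \eqref{eq:LV}, whose holonomy was just shown to be non-linearizable.
\end{proof}

\begin{remark}
The factor $i$ in \eqref{eq:LV} makes $\eps$ almost real, as Lemma~\ref{lem:flow} requires.
For a small real logistic term, $\eps$ is almost imaginary, and our renormalization does not apply.
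The preceding proof, applied to the line $\dot x=x(1-y-bx)$, $\dot y=\alpha y(x-1)$, still shows that for non-Brjuno $\alpha$ this system is non-linearizable for all $b$ outside a polar set.
We do not determine this set.
\end{remark}

\begin{proof}[Proof of Lemma~\ref{lem:holonomy}]
We first continue the holonomy of $V_0$ along explicit paths, and then perturb.

\paragraph{Paths in the leaves of $V_0$.}
The field $V_0$ has the multivalued first integral
\[
H=x^\gamma y^{1-\gamma}e^{1-\gamma x-(1-\gamma)y}.
\]
For $\theta\in[-\pi,\pi]$, put
\[
\xi(\theta)=\frac{(1-\gamma)\sin\gamma\theta}{\gamma\sin(1-\gamma)\theta}\,e^{i\theta},\qquad
\beta(\theta)=\gamma\xi^{1-\gamma}+(1-\gamma)\xi^{-\gamma},
\]
where $\arg\xi=\theta$ and $\xi(0)=1$.
The modulus of $\xi$ is chosen so that $\beta$ is real.
We have $\beta(0)=1$, $\beta(\pm\pi)=0$, and $d\beta/d\xi=\gamma(1-\gamma)\xi^{-\gamma-1}(\xi-1)\neq0$ for $\theta\neq0$.
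So $0\leq\beta\leq1$.

Let $U$ be the inverse of $u\mapsto ue^{1-u}$ with $U(0)=0$; it is the principal branch of the Lambert function, rescaled.
It is holomorphic in $\bbC\setminus[1,\infty)$ and continuous up to each side of the cut, and $1-U(\zeta)\sim\sqrt{2(1-\zeta)}$ as $\zeta\to1$.
For $w$ in $\Omega_\infty$, on either side of a slit, or at a tip, define
\[
\Gamma_w(\theta)=ze^{u-1}\bigl(\xi^{1-\gamma},\xi^{-\gamma}\bigr),\qquad u=U(z\beta(\theta)),
\]
with $\theta$ running from $\pi$ to $-\pi$.
On this path $\gamma x+(1-\gamma)y=z\beta e^{u-1}=u$, so a continuous branch of $H$ equals $z$.

The initial point of $\Gamma_w$ lies on $\Sigma$ and is linear in $z$.
We use $z$ as a coordinate on $\Sigma$.
Since $H=z$ there, $\Sigma$ is transverse to the foliation.
The final point of $\Gamma_w$ is the point $e^{2\pi i\gamma}z$ of $\Sigma$.
As $z\to0$, the paths converge in the blow-up to a clockwise loop on the divisor.

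The path $\Gamma_w$ meets a singular point only if $w$ is a tip and $\theta=0$.
On $\Gamma_0$ we have $\log\xi\sim i\theta$ and $1-u\sim\sqrt{\gamma(1-\gamma)}\,|\theta|$.
So $\Gamma_0$ enters $O_1$ along one separatrix and leaves along the other.

\paragraph{Away from the tip.}
Fix a small $\rho>0$.
The paths with $\dist(w,\bbZ)\geq\rho/2$ and $\Im w\geq-D-1$, together with the limit loop, form a compact family of non-singular paths.
The holonomy of $V_0$ along each of them is $w\mapsto w+\gamma$.
Therefore the holonomy of $V$ along them is defined and equals $w+\gamma+O(\nu)$.
It continues $F_V$, and it extends a fixed distance across each side of the slit with the same estimate.

\paragraph{Near the tip.}
By the Morse lemma, there are coordinates near $O_1$, covering the bidisc $|X|,|Y|\leq2$, in which $\frac1{2\pi i}\log H=c_0XY$.
We scale them so that $\Gamma_0$ goes along the axes from $(1,0)$ to $O_1$, and then to $(0,1)$.

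The separatrices of a saddle depend holomorphically on parameters, by the holomorphic Hadamard--Perron theorem \cite[Section 7]{IY}.
So after a change of coordinates $O(\nu)$-close to the identity, the axes are the separatrices of $V$.
Along the leaves in the bidisc,
\[
\frac{d\log X}{d\log Y}=-1+O(\nu).
\]
We order the eigenvalues so that the value of this expression at the singular point is $\lambda_1/\lambda_2=-(1+\eps)$.

Start at $(1,Y_0)$, where $Y_0$ is small and has a bounded argument.
Move $Y$ along a circle until its argument is $0$, and then along the real axis to $1$.
The lift stays in the bidisc and ends at a point $(\mathcal D(Y_0),1)$.
This defines the Dulac map $\mathcal D$, and
\[
\log\frac{\mathcal D(Y_0)}{Y_0}=O\left(\nu\log\frac1{|Y_0|}\right),\qquad
\mathcal D(Y_0e^{\pm2\pi i})=m^{\pm1}(\mathcal D(Y_0)).
\]
Here $m$ is the holonomy of $\{X=0\}$ along the clockwise unit circle.
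It is $O(\nu)$-close to the identity, and $m'(0)=e^{2\pi i\eps}$.

For small $w$, the leaf $\{c_0XY=w\}$ of $V_0$ is an annulus.
So the part of $\Gamma_w$ in the bidisc is homotopic to the path just described, for a determination of $\arg Y_0$ that differs from $\arg w$ by a constant.
Hence for $\rho/2\leq|w|\leq2\rho$ and small $\nu$,
\[
F_V=\mathcal H_{\mathrm{out}}\circ\mathcal D\circ\mathcal H_{\mathrm{in}},
\]
where $\mathcal H_{\mathrm{in}}$ and $\mathcal H_{\mathrm{out}}$ are the holonomies along the two outer parts of $\Gamma_0$.
They are $O(\nu)$-close to $w\mapsto w/c_0$ and $X\mapsto\gamma+c_0X$, respectively.

This formula continues $F_V$ up to the point $\mathcal H_{\mathrm{in}}^{-1}(0)=O(\nu)$.
Translate $w$ so that this point becomes $0$, move the slit accordingly, and put $v=\mathcal H_{\mathrm{out}}(0)$.
For $|w|\leq\rho$ we get
\[
F_V(w)-v=w\exp\bigl(O(\nu\log(1/|w|))\bigr)=w+O(\nu|w|^{1/2}).
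\]
Together with the estimate away from the tip, this proves (S1) and (S2).

\paragraph{The jump.}
Near $u=0$, put $m_\pm(u)=\mathcal H_{\mathrm{out}}\circ m^{\pm1}\circ\mathcal H_{\mathrm{out}}^{-1}(v+u)-v$.
Near the rest of $I_D$, put $m_\pm(u)=F_\pm\circ F_\mp^{-1}(v+u)-v$, where $F_\pm$ are the extensions of $F_V$ across the slit.
The two definitions agree on the overlap.
They give holomorphic maps on a neighborhood of $I_D$ that does not depend on $V$.
These maps are $O(\nu)$-close to the identity, fix $0$, and have multipliers $e^{\pm2\pi i\eps}$.
By the Schwarz lemma, $m_\pm(u)-e^{\pm2\pi i\eps}u=O(\nu|u|^2)$, which is (S3).
\end{proof}

\appendix
\section{The flow of the dilogarithm}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
The substitution $\chi(t)\mapsto-\overline{\chi(-\bar t)}$ changes the sign of $\eps$, so we may assume that $\eps<0$.
Put $s=|\eps|t$, $\delta=2\pi\gamma/|\eps|$ and $p=2\pi/\delta$.
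For $z=e^{2\pi i\chi}$ the equation becomes
\[
\dot z=zW(z),\qquad W(z)=i\delta+\Li(z).
\]
We need estimates that are uniform in $\delta>0$, so we also consider $\delta=0$.
We use three elementary facts.
\begin{itemize}
\item $\Im\Li>0$ in $\bbH$ and on the upper side of $(1,\infty)$, where $\Im\Li(x)=\pi\log x$.
\item $|\Li(-x)|<\Li(x)$ for $0<x\leq1$, and $|\Li(z)|\sim\frac12\log^2|z|$ at infinity.
\item $\Re\Li(e^{i\theta})=\frac{\pi^2}6-\frac{\pi\theta}2+\frac{\theta^2}4$ has positive derivative on $(\pi,2\pi)$.
\end{itemize}

\paragraph{The solution through the tip.}
For small $|w|$ and $\arg w\in[-3\pi/2,5\pi/2]$, we have $W=W(1)(1+O(|w|^{1/2}))$, and $|W(1)|$ is comparable to $1+\delta$.
So the time function $2\pi i\int_0^wdw/W$ is $C^1$-close to a translation in logarithmic coordinates.
Its inverse is a solution defined for $|s|\leq2c_1/(1+\delta)$, $\arg s\in[-\pi/2,3\pi/2]$, where $c_1$ is absolute.
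This solution satisfies (c) and the estimates in (b).

\paragraph{The time function in the upper half-plane.}
On $\overline{\bbH}\setminus\{0\}$, put
\[
\sigma(z)=\int_1^z\frac{d\zeta}{\zeta W(\zeta)}.
\]
This function has a finite limit at infinity.
Its imaginary part decreases along $[1,\infty]$, so it is negative on $(1,\infty]$.

Let $\delta>0$.
As $x\to+0$, we have $\Im\sigma(\pm x)\to+\infty$ and $\Im\sigma(x)-\Im\sigma(-x)\to0$.
Further,
\[
\frac d{dx}\Im\sigma(\pm x)=-\frac{\delta}{x(\delta^2+\Li(\pm x)^2)}
\]
whenever $\pm x<1$.
It follows that $\Im\sigma(-1)<\Im\sigma(1)=0$, and that $\Im\sigma<0$ on $(-\infty,-1]$.

\paragraph{The closed orbits reach the tip.}
Let $\delta>0$, and let $\Delta$ be the union of $\bbH$ and the open unit disc.
The origin is a center with eigenvalue $i\delta$.
So for large $\Im s$ there is a $p$-periodic solution $z(s)$ tending to $0$, with $z(\sigma(x))=x$ for small $x>0$.
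Let $y_0\geq0$ be the least number such that it extends to $\{\Im s>y_0\}$ with values in $\Delta$.

Each horizontal line in this half-plane is mapped to a closed orbit that winds once around $0$.
Since $\Im W=\delta$ on $[-1,1]$, the orbit crosses each real half-axis exactly once.
On its arc in $\overline{\bbH}$ we have $\sigma(z(s))\equiv s\pmod p$.
As $\Im\sigma(\infty)<0$, both $z$ and $\dot z$ are bounded.
Hence $z$ extends continuously to the line $\Im s=y_0$, and maps it to a non-constant closed orbit in $\overline\Delta$.

This orbit avoids $(-\infty,-1]$ and $(1,\infty)$, where $\Im\sigma<0$.
It can contain $1$ only if $y_0=0$.
Suppose that it touches the unit circle at $e^{i\theta}$, $\pi<\theta<2\pi$.
Then $\log|z|$ has a local maximum along the orbit, so $\Re W=0$ at this point.
We also have $W\neq0$, and $|z|$ does not increase there as $\Im s$ increases.
So $\Im W>0$.
But then, along the orbit,
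\[
\frac{d^2}{ds^2}\log|z|=\Im W\cdot\frac d{d\theta}\Re\Li(e^{i\theta})>0,
\]
a contradiction.

If $y_0>0$, the orbit lies in $\Delta$ and the solution extends further.
So $y_0=0$, and $z(s)=1$ exactly for $s\in p\bbZ$.
Near $s=0$, our solution coincides with the solution through the tip.

If $z(s_1)=z(s_2)$ with $s_1,s_2\in\bbH$, then $z(s_1+iy)=z(s_2+iy)$ for all $y>0$, so $s_1-s_2\in p\bbZ$.
Thus $z$ is a univalent function of $\zeta=e^{2\pi i(\gamma t+c_\chi)}$ in the disc of radius $e^{-2\pi\Im c_\chi}$.
It omits $1$, and $z=\zeta+\zeta^2/(i\delta)+\dots$.
By the theorems of Koebe and Bieberbach, the radius is at most $\min(4,2\delta)$.
This proves (a).

\paragraph{Estimates on the real axis.}
Put $\lambda(s)=\dist(s,p\bbZ)$.
We claim that for real $s$ with $\lambda(s)\geq c_1/(1+\delta)$,
\begin{equation}\label{eq:real}
|z|\leq C,\qquad|z-1|\geq c,\qquad|z|\leq C|W(z)|,\qquad|W(z)|\leq C/\lambda(s).
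\end{equation}
For $\delta$ bounded away from zero, this follows by compactness.
Indeed, the orbit through $1$ depends continuously on $\delta$, and in the time $\delta s$ it converges to the unit circle as $\delta\to\infty$.

Now let $\delta=0$.
The backward orbit of $1$ is the interval $(0,1)$.
The forward orbit starts in $\overline{\bbH}$, being a limit of those for $\delta>0$, and $\sigma(z(s))=s>0$ on it.
It cannot reach the real axis or infinity, because $\sigma\leq0$ on $(0,1]$, $\Im\sigma<0$ on $(1,\infty]$, and $\Im\sigma=\Im\sigma(\infty)<0$ on the negative half-axis.
Since $\sigma$ is bounded outside each neighborhood of $0$, the orbit tends to $0$.

For any $\delta\geq0$, the function $Y=1/z$ satisfies
\[
\dot Y=-i\delta Y-1-\omega(z),\qquad\omega(z)=\Li(z)/z-1,
\]
where $|\omega(z)|\leq|z|$ for $|z|\leq1$.
For $\delta=0$ this gives $Y(s)\sim-s$ as $s\to\pm\infty$.
Let $Y_*(s)=(e^{-i\delta s}-1)/(i\delta)$, which solves the equation without $\omega$.
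Fix $s_0\geq20$ such that $|Y(\pm s_0)\pm s_0|<s_0/20$ for $\delta=0$.
Then for all small $\delta$, the inequality
\[
|Y(s)-Y_*(s)|\leq|s|/10
\]
holds strictly at $s=\pm s_0$.
It persists for $s_0\leq|s|\leq\pi/\delta$.
Indeed, $|Y_*|\geq2|s|/\pi$ there, so as long as the inequality holds we have $|Y|\geq|s|/2\geq10$.
Therefore $|Y-Y_*|$ grows at a rate of at most $|\omega|\leq1/10$.

On this range $|z|\leq2/|s|$, and
\[
W/z=e^{-i\delta s}+i\delta(Y-Y_*)+\omega
\]
has modulus between $1/2$ and $3/2$.
This gives \eqref{eq:real} for $s_0\leq|s|\leq p/2$.
For $|s|\leq s_0$, it follows from the convergence to the orbit with $\delta=0$.

\paragraph{Extension off the real axis.}
By the maximum principle in the coordinate $\zeta$, the functions $z$ and $z/W$ are bounded by $C$ on $\bbH$.

Let $s$ be as in \eqref{eq:real}, and let $w_0$ be the corresponding value of $\chi$.
It lies at a definite distance from the tips.
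In a disc of small absolute radius about $w_0$ in $\widehat\Omega_{\infty,1/8}$, we have $|dW/dw|\leq C|z|\leq C|W(w_0)|$.
Shrinking the radius, we get $|W-W(w_0)|\leq|W(w_0)|/2$ there.
Since $dw/ds=W/(2\pi i)$ and $|W(w_0)|\leq C/\lambda(s)$, the solution extends to the disc of radius $c\lambda(s)$ about $s$, and it satisfies the estimates in (b) there.
These discs and the sectors at the tips cover the set
\[
\left\{0<\Re s<p,\ \ 0\geq\Im s>-c\left(\tfrac1{1+\delta}+\lambda(\Re s)\right)\right\}.
\]
Returning to the time $t$, we obtain (b).
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ahl} L.~Ahlfors, \emph{Lectures on quasiconformal mappings}, Van Nostrand, 1966.
\bibitem{Brj} A.~D.~Brjuno, Analytic form of differential equations I, II, \emph{Trudy Moskov. Mat. Obshch.} 25 (1971), 119--262; 26 (1972), 199--239.
\bibitem{Che} D.~Cheraghi, Typical orbits of quadratic polynomials with a neutral fixed point: non-Brjuno type, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 52 (2019), 59--138.
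\bibitem{CMR} C.~Christopher, P.~Marde\v si\'c, C.~Rousseau, Normalizable, integrable, and linearizable saddle points for complex quadratic systems in $\bbC^2$, \emph{J. Dynam. Control Systems} 9 (2003), 311--363.
\bibitem{CR} C.~Christopher, C.~Rousseau, Normalizable, integrable and linearizable saddle points in the Lotka--Volterra system, \emph{Qual. Theory Dyn. Syst.} 5 (2004), 11--61.
\bibitem{DLZ} D.~Dudko, Y.~Luo, R.~Zhang, Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials, arXiv:2610.37468.
\bibitem{Gey} L.~Geyer, Brjuno optimality and small cycles for rational maps and meromorphic functions of finite type, arXiv:2612.29380.
\bibitem{GK} N.~Goncharuk, Yu.~Kudryashov, Genera of non-algebraic leaves of polynomial foliations of $\bbC^2$, arXiv:1407.7878.
\bibitem{Il78} Yu.~Ilyashenko, Topology of phase portraits of analytic differential equations on a complex projective plane, \emph{Trudy Sem. Petrovsk.} 4 (1978), 83--136.
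\bibitem{Il79} Yu.~Ilyashenko, Divergence of series that reduce an analytic differential equation to linear normal form at a singular point, \emph{Funktsional. Anal. i Prilozhen.} 13 (1979), no.~3, 87--88.
\bibitem{IY} Yu.~Ilyashenko, S.~Yakovenko, \emph{Lectures on analytic differential equations}, Amer. Math. Soc., 2008.
\bibitem{IS} H.~Inou, M.~Shishikura, The renormalization for parabolic fixed points and their perturbation, preprint, 2008.
\bibitem{KV} K.~Khanin, E.~Vul, Circle homeomorphisms with weak discontinuities, \emph{Adv. Soviet Math.} 3 (1991), 57--98.
\bibitem{Kl} M.~Klimek, \emph{Pluripotential theory}, Oxford Univ. Press, 1991.
\bibitem{MMY} S.~Marmi, P.~Moussa, J.-C.~Yoccoz, The Brjuno functions and their regularity properties, \emph{Comm. Math. Phys.} 186 (1997), 265--293.
\bibitem{PM} R.~P\'erez-Marco, Total convergence or general divergence in small divisors, \emph{Comm. Math. Phys.} 223 (2001), 451--464; numbering as in arXiv:math/0009029.
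\bibitem{PMY} R.~P\'erez-Marco, J.-C.~Yoccoz, Germes de feuilletages holomorphes \`a holonomie prescrite, \emph{Ast\'erisque} 222 (1994), 345--371.
\bibitem{Sh} M.~Shishikura, Bifurcation of parabolic fixed points, in \emph{The Mandelbrot set, theme and variations}, Cambridge Univ. Press, 2000, 325--363.
\bibitem{Yoc} J.-C.~Yoccoz, Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques, \emph{Ast\'erisque} 231 (1995), 3--88.
\end{thebibliography}

\end{document}
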